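# Leray Solutions of the Stochastic Navier–Stokes Equations Cannot Be Constructed on a Prescribed Separable Basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Leray solutions of the 3D stochastic Navier–Stokes equations exist on a stochastic basis that depends on the data, or on a fixed but nonseparable Loeb space. We show that no separable basis can be fixed in advance. For every separable filtered probability space we construct a small deterministic force for which the equations on $\mathbb R^3$ have no Leray solution on that space, whichever of its Wiener processes drives them. The same force excludes every filtration generated by independent increments. It works for all regular additive noises that do not vanish at the origin.

## 1 Introduction

The Navier–Stokes equations with additive noise,
$$du+(u\cdot\nabla u-\Delta u+\nabla p)\,dt=f\,dt+G\,dW,\qquad \nabla\cdot u=0,\qquad u(0)=0,\tag{1.1}$$
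have global solutions in three dimensions that satisfy Leray's energy inequality. The usual compactness arguments produce *martingale* solutions [FG, MR, FR]. The filtered probability space is then an output of the proof, and it changes with the data. This is inconvenient in control theory, in the study of attractors and in numerical analysis, where many problems have to be posed on one space.

There have been several approaches to solving (1.1) on a basis given in advance. Bensoussan and Temam [BT] used a measurable selection, which does not give adaptedness. Hofmanová, Zhu and Zhu [HZZ1] obtained solutions adapted to the noise by convex integration, outside the Leray class. Gess and Lasarzik [GL] recently obtained adapted measure-valued solutions. Capiński and Cutland [CC] showed that a sufficiently rich basis, an adapted Loeb space, can be fixed once and for all; see also [CK]. Such a space is not separable.

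This leaves the question of whether some separable basis can play the same role. To the best of our knowledge it has not been answered, even for the Wiener space with its canonical process (see the discussion in [GL]). The non-uniqueness theorems for forced equations [ABC1, BJLZ, HZZ2] do not decide it, since they produce solutions and exclude none.

In this article we give a negative answer on $\mathbb R^3$. The force is smooth except at one space-time point, and it is arbitrarily small in $L^1_tL^2_x\cap L^2_tH^{-1}_x$. The result does not cover forces that are smooth everywhere.

The obstruction is different from the one in Tsirelson's equation [Ts]. That equation has no solution adapted to its driving Brownian motion, but it can be solved on the Wiener space if another Brownian motion is used. Here we must exclude every choice, and for this we need Vershik's phenomenon of non-standard filtrations [Ve, ES, DFST]. We force every Leray solution to carry a finite-state chain along times $t_k\downarrow0$. The chain is a variant of a finite-field example of Tsirelson, described in [CL]. The times are chosen as in Vershik's lacunary isomorphism theorem.

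The analytic work consists in building this chain into the equations, and there are three difficulties. First, we must control all Leray solutions, whatever they do near $t=0$. We use the energy inequality to return them to a perturbative regime at every stage. Second, the noise is negligible at small scales. We damp the solution to the level of the noise and then amplify both, using the unstable self-similar flow of Albritton, Brué and Colombo [ABC1, ABC2]. Third, one deterministic force must apply a prescribed nonlinear function to an unknown state. We obtain squaring from the second variation of the flow and build all step functions from it.

Making a fluid compute was proposed by Tao [Ta], and forced flows that simulate machines appear in [OA]. Steering a family of states by one control is the subject of ensemble control [AS]. We use no results from these works.

**Organization of the Article.** Section 2 states the main result. Section 3 constructs damping and amplifying flows, and Section 4 uses them to realize step functions. Section 5 embeds finite-state chains into Leray solutions. Section 6 proves the main theorem and Section 7 gives applications. The Appendix treats weak–strong uniqueness and existence.

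## 2 The Problem Set-Up

### 2.1 Basic Operators

Let $H$ be the space of divergence-free fields in $L^2(\mathbb R^3)$, with norm $|\cdot|$. We write $H^m$ for the divergence-free Sobolev space with norm $\|\cdot\|_m$, and $H^\infty=\bigcap_mH^m$. We set $V=H^1$ and $\|\cdot\|=\|\cdot\|_1$. With $\Pi$ the Leray projector, put
$$B(u,v)=\Pi(u\cdot\nabla v),\qquad K_Uv=B(U,v)+B(v,U).$$

The noise is $GW=\sum_jg_jW_j$, where the $W_j$ are independent Brownian motions. We call $G$ *admissible* if
$$\|G\|^2:=\sum_j\|g_j\|_3^2<\infty\quad\text{and}\quad |G(0)|>0,\qquad\text{where } |G(x)|^2:=\sum_j|g_j(x)|^2 .$$

### 2.2 Stochastic Bases

A *basis* is a filtered probability space $\mathcal S=(\Omega,\mathcal F,(\mathcal F_t)_{t\le1},\mathbb P)$ satisfying the usual conditions. No Wiener process is singled out. The basis is *separable* if $L^2(\Omega,\mathcal F_1,\mathbb P)$ is separable.

It is *noise-generated* if there are $\sigma$-fields $\mathcal G_{s,t}$, $0<s<t\le 1$, such that $\mathcal G_{s,t}$ is independent of $\mathcal F_s$ and, up to null sets,
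$$\mathcal G_{r,t}=\mathcal G_{r,s}\vee\mathcal G_{s,t},\qquad \mathcal F_t=\mathcal F_0\vee\bigvee_{0<s<t}\mathcal G_{s,t}.$$
Examples are the filtrations of Wiener and Lévy processes of any dimension, enlarged at time zero by any independent $\sigma$-field.

### 2.3 Definition of Leray Solutions and Statement of the Main Result

**Definition 2.1.** Let $f\in L^1(0,1;L^2)$ and $0<T\le1$. A *Leray solution on $\mathcal S$* over $[0,T]$ consists of an $(\mathcal F_t)$-Wiener process $W=(W_j)$ and an adapted process $u$ with the following properties.

(i) The paths of $u$ are weakly continuous in $H$, and $\mathbb E\big(\sup_t|u|^2+\int_0^T|\nabla u|^2\big)<\infty$.

(ii) Almost surely, $u(t)=\int_0^t(\Delta u-B(u,u)+\Pi f)\,ds+GW(t)$ in $V'$ for all $t$.

(iii) The process
$$\mathcal E(t)=|u(t)|^2+2\int_0^t|\nabla u|^2-2\int_0^t(f,u)-t\sum_j|g_j|^2$$
satisfies $\mathbb E\,\mathcal E(t)\le0$ for all $t$. For almost every $s$, it satisfies $\mathbb E[\mathcal E(t)\,|\,\mathcal F_s]\le\mathcal E(s)$ for all $t>s$.

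**Theorem 2.1.** *Let $\mathcal S_1,\mathcal S_2,\dots$ be separable bases and let $\varepsilon>0$. There is a deterministic force $f$ on $[0,1]\times\mathbb R^3$, compactly supported and smooth outside the point $(0,0)$, with*
$$\|f\|_{L^1_tL^2_x}+\|f\|_{L^2_tH^{-1}_x}\le\varepsilon,$$
*such that the following holds. For every admissible $G$ and every $T\in(0,1]$, equation (1.1) has no Leray solution over $[0,T]$ on any $\mathcal S_i$, nor on any noise-generated basis.*

**Remark 2.1.** Condition (iii) is the supermartingale energy inequality of [FR]. It follows from the pathwise inequality
$$\mathcal E(t)-\mathcal E(s)\le2\int_s^t(u,G\,dW)\qquad\text{for $s=0$ and a.e. $s$, and all $t>s$.}\tag{2.1}$$
For each $f$ and $G$ a Leray solution exists on *some* separable basis (Proposition A.1). Hence the force in Theorem 2.1 has to depend on the bases. After translating $f$, the theorem applies to any nonzero noise with $\|G\|<\infty$.

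## 3 Self-Similar Backgrounds and Uniform Estimates

Throughout, $C$ denotes a large constant and $r$ a small one. They depend only on the finitely many backgrounds fixed below.

### 3.1 Frames and Operations

A *frame* consists of a time $t_0$, a scale $s>0$, a center $x_0$ and a matrix $R\in O(3)$. In this frame a velocity field $u$ is represented by
$$sR^{-1}u(t_0+s^2t,\,x_0+sRx).$$
The deterministic equations have the same form in all frames. A force with a given representation has norm proportional to $s^{1/2}$, both in $L^1_tL^2_x$ and in $L^2_t\dot H^{-1}_x$. By the *cost* of a force we mean the sum of these two norms.

Changing $x_0$ and $R$ acts on $V$ by an isometry $g$, which we call a *rigid motion*. Multiplying the scale by $\lambda$ acts by $D_\lambda v=\lambda v(\lambda\,\cdot)$. We write $D=D_2$, so that $|Dv|=2^{-1/2}|v|$.

Given an *ambient path* $z\in C_tH^3$, we call $u$ a *strong solution* if $u-z\in C_tV$ and
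$$\partial_t(u-z)=\Delta u-B(u,u)+\Pi f .$$
For (1.1) we take $z=GW-GW(t_0)$. For the deterministic equation we may take any $z$ that is constant in time. On bounded time intervals,
$$\|e^{t\Delta}B(v,w)\|\le Ct^{-3/4}\|v\|\|w\|,\qquad\|e^{t\Delta}v\|\le Ct^{-1/2}|v|.\tag{3.1}$$
These bounds give local existence, uniqueness and smooth dependence on the data. In a frame of scale $s\le1$, the representation of $z$ has $H^3$ norm at most $Cs^{-1/2}\|z\|_3$.

An *operation* consists in running the deterministic equation with a force in $C_c^\infty((0,T)\times\mathbb R^3)$ and then changing frame. It defines a smooth map $\Phi$ on an open subset of $V$. Operations can be composed. A translation $v\mapsto v+h$, with $h\in H^\infty$, is a limit of operations uniformly on compact sets, as one sees by using short impulses. Continuous dependence gives the following.

> **(R)** Let $\Phi$ be defined on a compact set $\mathcal K\subset V$. Suppose the initial state is close enough to $v\in\mathcal K$, and the ambient path is small enough in $C_tH^3$. Then the strong solution exists and its final state is close to $\Phi(v)$, uniformly in $v$.

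A *background* is a divergence-free field $U\in C_c^\infty((0,T)\times\mathbb R^3)$. We run it with the force $\partial_tU-\Delta U+U\cdot\nabla U$. The resulting map $S_U$ fixes $0$. It sends a neighborhood of $0$ in $V$ smoothly into every $H^m$. Its derivative at $0$ is $L_U(T,0)$, where $L_U$ is the propagator of $\partial_tv=\Delta v-K_Uv$.

A *period* of scale $s$ consists in running a background on $[0,3]$ in a frame of scale $s$ and then doubling the scale. Its map and its linearization are
$$F_U=DS_U,\qquad\Lambda_U=DL_U(3,0).$$
For $\zeta:[0,3]\to\mathbb R^3$ we put
$$b_U[\zeta]=-\int_0^3DL_U(3,t)\big(\zeta(t)\cdot\nabla U(t)\big)\,dt .$$

**Lemma 3.1.** *Consider a period of scale $s\le1$, during which $\|z\|_3\le\alpha\le1$, with $s\alpha\le r$. If $u-z$ is initially represented by $w$, with $\|w\|\le r$, then at the end it is represented by*
$$F_U(w)+s\,b_U[\zeta]+O\big(s\alpha(s^{1/2}+\|w\|)\big),\qquad \zeta(t)=R^{-1}z(t_0+s^2t,x_0).$$

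*Proof.* Let $Z$ represent $z$. The field $w=u-U-Z$ solves
$$\partial_tw-\Delta w+K_{U+Z}w+B(w,w)=h,\qquad h=-K_UZ+\Delta Z-B(Z,Z).$$
We have $\|Z\|_{W^{1,\infty}}\le Cs\alpha$. On the support of $U$, both $Z-s\zeta$ and $\nabla Z$ are $O(s^2\alpha)$. Also $|\Delta Z|+|B(Z,Z)|\le Cs^{3/2}\alpha$. Therefore $h=-s\zeta\cdot\nabla U+O(s^{3/2}\alpha)$ in $L^\infty_tH$.

By (3.1) and the implicit function theorem, $w(3)$ is a smooth function of
$$(w(0),Z,h)\in V\times L^\infty_tW^{1,\infty}\times L^\infty_tH$$
near the origin. Its derivative in $Z$ vanishes at the origin. Taylor's formula gives the result. ∎

### 3.2 Backgrounds with a Prescribed Exponent

We use the following result ([ABC1, Theorem 1.3]; for the size of $\omega$, see [ABC2, Theorem 2.1] and the comment after it).

> There is a divergence-free $\bar U\in C_c^\infty(\mathbb R^3)$ such that the Navier–Stokes equations linearized about $t^{-1/2}\bar U(x/\sqrt t)$ have a nonzero complex solution $t^{\omega-1/2}\eta(x/\sqrt t)$, with $\eta\in H^\infty$ and $\operatorname{Re}\omega\ge10$.

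**Lemma 3.2.** *For each $a\in(-\frac12,3]$ there is a background $U$ on $[0,3]$ for which $\Lambda=\Lambda_U$ has the following properties. There are an integer $d\ge0$, a finite-dimensional invariant space $E\subset H^\infty$ and a bounded operator $0\ne Q:V\to E$ such that*
$$\big\|\Lambda^n/\Gamma_n-\Theta^nQ\big\|_{V\to V}\to0,\qquad\Gamma_n:=(n+1)^d2^{an},\quad\Theta:=2^{-a}\Lambda|_E .$$
*The operator $\Theta$ is diagonalizable over $\mathbb C$, with eigenvalues of modulus one. Every nonzero $h\in E$ satisfies $\hat h\ne0$ almost everywhere.*

*Proof.* By Duhamel's formula and Rellich's theorem, $\Lambda_U-De^{3\Delta}$ is compact on $H$. So the essential spectral radius of $\Lambda_U$ is at most $2^{-1/2}$. The operator $\Lambda_U$ depends norm-continuously on $U\in L^4_tL^\infty_x$. Hence the maximum of $2^{-1/2}$ and the spectral radius is continuous in $U$ [Ka, Chapter IV, §3].

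The self-similar flow above, restricted to $1\le t\le4$, gives the eigenvalue $4^\omega$. Cutting it off near the endpoints gives a background $U_1$ with spectral radius greater than $8$. By the intermediate value theorem, some multiple $U=\beta U_1$ has spectral radius $2^a$.

Let $E$ be the real part of the span of the eigenvectors whose eigenvalues have modulus $2^a$. Let $d+1$ be the size of the largest Jordan block for these eigenvalues. The Jordan decomposition gives the asymptotics on $H$. They hold on $V$, and $E\subset H^\infty$, because $\Lambda$ maps $H$ into every $H^m$.

Let $0\ne h\in E$. Concatenate periods of scales $2^{-i}$, $i\ge1$, into a background $\tilde U$ on $(0,1)$. The vectors $\Lambda^{-i}h$ define a solution $v$ of the linearized equation with $v(1)=h$. Since $a>-1/2$, we have $|v(t)|\to0$ as $t\to0$. Thus
$$h=-\int_0^1e^{(1-t)\Delta}\Pi\,\nabla\cdot(\tilde U\otimes v+v\otimes\tilde U)\,dt .$$
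The tensor here is bounded in $L^1$ and supported in a fixed ball. So $\hat h$ is real analytic on $\mathbb R^3\setminus\{0\}$, and it vanishes only on a null set. ∎

We shall use the inequalities $\|\Lambda^n\|\le C\Gamma_n$ and $\Gamma_{n-j}\le2^{-aj}\Gamma_n$. By recurrence of rotations on a torus, the set $\{n:\|\Theta^n-I\|\le\tau\}$ has bounded gaps for every $\tau>0$.

We fix three such backgrounds. They and their associated objects carry the superscripts $-$, $0$, $+$, and their exponents are
$$a^-=-\tfrac14,\qquad a^0=\tfrac54,\qquad a^+=\tfrac94 .$$
The next lemma allows us to connect them.

**Lemma 3.3.** *Let $0\ne\nu\in V'$.*

(i) *If $v\in V$ and $\hat v\neq0$ a.e., then $\nu(gv)\ne0$ for some rigid motion $g$.*

(ii) *Define $k_U$ by $\nu(b_U[\zeta])=\int_0^3k_U\cdot\zeta\,dt$. There is a background $U_1$ such that, for $U=\beta U_1$ and all small $\beta>0$, the values of $k_U$ span $\mathbb R^3$ and $\int k_U\,dt\ne0$.*

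*Proof.* (i) Suppose $\nu(gv)=0$ for all $g$. Varying the translation shows that $\overline{\hat\nu(\xi)}\cdot R\hat v(R^{-1}\xi)=0$ for a.e. $(\xi,R)$. Average the squared modulus over the stabilizer $O(2)$ of $\xi$, which acts irreducibly on the complexification of $\xi^\perp$. This gives $|\hat\nu(\xi)|\,|\hat v(R^{-1}\xi)|=0$ for a.e. $(\xi,R)$. Hence $\nu=0$, a contradiction.

(ii) As $\beta\to0$, the function $k_{\beta U_1}/\beta$ converges uniformly to $k$, where
$$c\cdot k(t)=-\nu\big(De^{(3-t)\Delta}(c\cdot\nabla U_1(t))\big).$$
For $c\ne0$, the fields $c\cdot\nabla\varphi$, with $\varphi$ a divergence-free test field, are dense in $V$. So for each $t$ the linear map $U_1(t)\mapsto k(t)$ is onto $\mathbb R^3$. Take $U_1$ concentrated near three distinct times, at which $k$ takes linearly independent values. ∎

### 3.3 Long Sequences of Periods

Write $F=F_U=\Lambda+\mathcal N$, where $\mathcal N(w)=O(\|w\|^2)$. We consider recursions
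$$w_{j+1}=F(w_j)+b_j+\varrho_j,\qquad0\le j<n.\tag{3.2}$$
The bounds on $\varrho_j$ below are assumed only while the $w_j$ stay near $0$. The proofs show that they do.

**Lemma 3.4 (Amplification).** *Let $a>0$. There is a map $\Psi$, smooth from a neighborhood of $0$ in $E$ into every $H^m$, with $\Psi(h)=h+O(\|h\|^2)$ and with the following property. Suppose that $A,\theta\le r$ and*
$$\|w_0\|\le \frac A{\Gamma_n},\qquad\|b_j\|\le\frac{A\,2^{(a-1/8)j}}{\Gamma_n},\qquad\|\varrho_j\|\le\theta\,2^{-(n-j)/8}\big(2^{-a(n-j)}+\|w_j\|\big).$$
*Then $\|w_n-\Psi(h)\|\le C\theta+o(1)$, uniformly as $n\to\infty$, where*
$$h=\Gamma_n\Theta^n\Big(Qw_0+\sum_{j<n}\Lambda^{-1-j}Qb_j\Big),\qquad \|h\|\le CA .$$

*Proof.* Put $\omega_i=w_{n-i}$ for $0\le i\le n$. Then
$$\omega_i=y_i+\sum_{i<k\le n}\Lambda^{k-i-1}\varrho_{n-k}+\sum_{i<k\le n}\Lambda^{k-i-1}\mathcal N(\omega_k),$$
where
$$y_i=\Lambda^{n-i}w_0+\sum_{j<n-i}\Lambda^{n-i-1-j}b_j .$$
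The hypotheses give $\|y_i\|\le CA2^{-ai}$. Downward induction on $i$ gives $\|\omega_i\|\le C(A+\theta)2^{-ai}$. Indeed, under this bound for the indices $k>i$, the two sums are $O(\theta2^{-ai})$ and $O((A+\theta)^22^{-2ai})$ respectively.

Extend the sequences by zero and give them the norm $\sup_i2^{3ai/4}\|\omega_i\|$. In this space the map
$$\mathbf N(\omega)_i=\sum_{k>i}\Lambda^{k-i-1}\mathcal N(\omega_k)$$
is smooth near $0$ and quadratically small. So for small $y$ the equation $\omega=y+\mathbf N(\omega)$ has a unique small solution $\Omega(y)$, and $\Omega$ is smooth. Define
$$\Psi(h)=\Omega\big((\Lambda^{-i}h)_{i\ge0}\big)_0 .$$
This sequence satisfies $\Omega_0=F(\Omega_1)$, which gives smoothness into $H^m$.

By Lemma 3.2, $\Lambda^{n-k}/\Gamma_n-\Lambda^{-k}\Theta^nQ\to0$ for each fixed $k$. Dominated convergence gives $y-(\Lambda^{-i}h)_i\to0$ in the sequence norm, uniformly. The Lipschitz continuity of $\Omega$ completes the proof. ∎

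**Lemma 3.5 (Damping).** *Let $a=-1/4$. Suppose that $\|w_0\|\le r$, $\theta\le r$, $\theta'\le1$ and*
$$\|b_j\|\le\theta2^{-(n-j)},\qquad\|\varrho_j\|\le\theta2^{-(n-j)}(\theta'+\|w_j\|).$$
*Then $\|F^n(w_0)-\Lambda^nw_0\|\le C\Gamma_n\|w_0\|^2$, and*
$$w_n=F^n(w_0)+\sum_{j<n}\Lambda^{n-1-j}b_j+O\big(\theta(\theta+\theta'+\Gamma_n)\big).$$
*The sum is $O(\theta)$.*

*Proof.* We have
$$\sum_{j<n}\Gamma_{n-1-j}\Gamma_j^2\le\Gamma_n\sum_j2^{(j+1)/4}\Gamma_j^2\le C\Gamma_n .$$
By induction this gives $\|F^j(w_0)\|\le C\Gamma_j\|w_0\|$, and then the first assertion.

The difference $d_j=w_j-F^j(w_0)$ satisfies
$$d_{j+1}=\Lambda d_j+b_j+\varrho_j+O\big((\Gamma_j\|w_0\|+\|d_j\|)\|d_j\|\big).$$
Induction gives $\|d_j\|\le C\theta2^{-(n-j)}$. The last two terms therefore contribute to $d_n$ at most
$$C\theta\sum_{j<n}\Gamma_{n-1-j}2^{-(n-j)}(\theta'+\theta+\Gamma_j)\le C\theta(\theta'+\theta+\Gamma_n).\qquad∎$$

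## 4 Realization of Step Functions

In Lemma 4.1 we shall fix a nonzero $h_0\in E^0$ and a number $r_0>0$. A real number $x$ with $|x|\le r_0$ is then encoded by the state
$$[x]:=\Psi^0(xh_0).$$
The goal of this section is the following result.

**Proposition 4.1.** *Let $\nu(h)=e\cdot h(x_*)$, where $e$ is a unit vector and $x_*\in\mathbb R^3$. Let $\mathcal K\subset E^+$ be compact. Suppose that $\nu(\mathcal K)$ lies in a finite union of disjoint compact intervals, and let $P$ be constant on each of them, with $|P|<r_0$. For every $\eta>0$ there are arbitrarily small $\gamma>0$ and operations $\Phi$ such that*
$$\big\|\Phi(\Psi^+(\gamma h))-[P(\nu(h))]\big\|\le\eta\qquad\text{for all }h\in\mathcal K .$$

### 4.1 Reading a Point Value

**Lemma 4.1.** *There are a linear map $M:\mathbb R^3\to E^0$, a unit vector $c_0$ with $h_0:=Mc_0\ne0$, a number $r_0>0$ and a sequence $\kappa_n\to\infty$ with the following property. For each $x_1\in\mathbb R^3$ and $R\in O(3)$ there are operations $\Phi_n$ such that*
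$$\Phi_n(v)-\Psi^0\big(\kappa_nMR^{-1}v(x_1)\big)\to0\quad\text{in }V$$
*as $n\to\infty$ and $\|v\|_3\to0$, uniformly under the condition $\kappa_n|v(x_1)|\le2r_0$.*

*Proof.* We omit the superscript $0$ and restrict $n$ to a sequence along which $\Theta^n\to I$. Use frames with center $x_1$ and orientation $R$. Run one period of scale $2^{-n-1}$ with a background $U'$, to be chosen. Then run $n$ periods with background $U$, of scales $s_j=2^{j-n}$.

Take the ambient path $z\equiv v$, so that $u-z$ vanishes initially. Put $c=R^{-1}v(x_1)$ and $\sigma=\|v\|_3$. Lemma 3.1 gives (3.2) with
$$w_0=2^{-n-1}b_{U'}[c]+O(\sigma2^{-3n/2}),\qquad b_j=s_jb_U[c],\qquad\|\varrho_j\|\le C\sigma s_j(s_j^{1/2}+\|w_j\|).$$
Let $\kappa_n=2^{-n}\Gamma_n$. Since $1\le a-\frac18$ and $a+\frac18\le\frac32$, Lemma 3.4 applies with $\theta=C\sigma$ and $A=C(\kappa_n|c|+\sigma)$. It gives $h=\kappa_nMc+o(1)$, where
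$$Mc=\tfrac12Qb_{U'}[c]+\sum_{j\ge0}2^j\Lambda^{-1-j}Qb_U[c].$$
If $M=0$ for $U'=0$, then Lemma 3.3(ii) provides a $U'$ with $M\ne0$. Finally, the ambient path contributes $O(\sigma)$ to the state at scale $1$. ∎

### 4.2 The Second Variation

For $\varphi_0,\chi_0\in H^\infty$ we have, in $H^3$,
$$S_U\big(\epsilon\varphi_0+\epsilon^2\chi_0+O(\epsilon^3)\big)=\epsilon\varphi(T)+\epsilon^2\chi(T)+O(\epsilon^3),$$
where
$$\partial_t\varphi=\Delta\varphi-K_U\varphi,\qquad\partial_t\chi=\Delta\chi-K_U\chi-B(\varphi,\varphi).\tag{4.1}$$
System (4.1) makes sense for any piecewise continuous $U$ with values in $H^\infty$. Backgrounds are dense among such fields in every $L^1_tH^m$. So its solutions can be approximated in every $H^m$ by solutions with backgrounds.

We also use a classical theorem [UY, SY]: a divergence-free datum in $C_c^\infty(\mathbb R^3)$ that is axisymmetric without swirl generates a solution of the Euler equations in $C(\mathbb R;H^m)$, for all $m$.

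**Lemma 4.2.** *Let $Z$ be such a datum and let $x_0\in\mathbb R^3$. Given finitely many pairs $(\varphi_0,\chi_0)$, there are backgrounds $U_\delta$ for which the final values of (4.1) satisfy, as $\delta\to0$,*
$$\varphi(x_0+\delta\,\cdot)\to\varphi_0(x_0)-\varphi_0(x_0)\cdot\nabla Z,\qquad\chi(x_0+\delta\,\cdot)\to\chi_0(x_0)-\chi_0(x_0)\cdot\nabla Z\qquad\text{in }C^1_{\rm loc}.$$

*Proof.* Let $Y$ solve the Euler equations on $[0,1]$ with $Y(1)=Z$. By the approximation remark we may take
$$U_\delta=\delta^{-2}Y\big(t/\delta^3,(x-x_0)/\delta\big),\qquad0\le t\le\delta^3 .$$
In the variables $t/\delta^3$ and $(x-x_0)/\delta$, system (4.1) becomes
$$\partial_t\varphi=\delta\Delta\varphi-K_Y\varphi,\qquad\partial_t\chi=\delta\Delta\chi-K_Y\chi-\delta^2B(\varphi,\varphi).$$
Write $\varphi=\varphi_0(x_0+\delta\,\cdot)+w$ and $c=\varphi_0(x_0)$. In every $C_tH^m$,
$$\partial_tw-\delta\Delta w+K_Yw=-c\cdot\nabla Y+o(1).$$
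Differentiating the Euler equations in the direction $c$ shows that $-t\,c\cdot\nabla Y$ solves this equation without the viscous term and the error. The $H^m$ energy estimates are uniform in $\delta$, so $w\to-t\,c\cdot\nabla Y$. It follows that $\|B(\varphi,\varphi)\|_m\le C\delta^{-1/2}$. The same argument then applies to $\chi$. ∎

**Lemma 4.3.** *If $\varphi_0\ne0$, there are a background $U$ and a point $x_1$ such that $\varphi(T,x_1)=0$ and $\chi(T,x_1)\ne0$.*

*Proof.* **Step 1.** We first arrange that $\varphi\times\chi\not\equiv0$. Call a pair *reachable* if it is attained by (4.1) with a piecewise constant $U$ taking values in $H^\infty$. Suppose that $\varphi\times\chi\equiv0$ for all reachable pairs. Differentiating in time gives, for every reachable pair and every $U\in H^\infty$,
$$K_U\varphi\times\chi+\varphi\times K_U\chi=0,\qquad\Delta\varphi\times\chi+\varphi\times\Delta\chi=\varphi\times B(\varphi,\varphi).\tag{4.2}$$

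On $\{\varphi\ne0\}$ we have $\chi=\rho\varphi$ with $\rho$ smooth. Take a point of this set as the origin, and put
$$c=\varphi(0),\qquad b=\nabla\rho(0),\qquad\zeta=\chi-\rho(0)\varphi .$$
Then $\zeta(0)=0$ and $(U\cdot\nabla\zeta)(0)=(b\cdot U(0))c$. The first identity in (4.2) gives $e\cdot K_U\zeta(0)=0$ for every $e\perp c$. The Lie bracket of divergence-free fields is divergence free, so
$$K_U\zeta=\zeta\cdot\nabla U-U\cdot\nabla\zeta+2\Pi(U\cdot\nabla\zeta).$$
Hence $e\cdot\Pi(U\cdot\nabla\zeta)(0)=0$. Take $U=Z(\cdot/\delta)$, with $Z$ a divergence-free Schwartz field, and let $\delta\to0$. We obtain $e\cdot\Pi((b\cdot Z)c)(0)=0$, that is,
$$\int(e\cdot\xi)(c\cdot\xi)\,|\xi|^{-2}\,b\cdot\hat Z\,d\xi=0 .$$
The choice $\hat Z=(e\cdot\xi)(c\cdot\xi)\big(|\xi|^2b-(b\cdot\xi)\xi\big)\exp(-|\xi|^2)$, with $e\neq0$, forces $b=0$. Thus $\rho$ is locally constant.

The second identity in (4.2) now gives $\varphi\times B(\varphi,\varphi)\equiv0$ for all reachable pairs. Differentiate this in time and keep the terms containing $U$. Since $K_U\varphi=K_\varphi U$, we find
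$$K_\varphi U\times B(\varphi,\varphi)+\varphi\times K_\varphi K_\varphi U=0 .$$
Take again $U=Z(\cdot/\delta)$, and let $c=\varphi(0)\neq0$. After rescaling, $\delta K_\varphi U\to c\cdot\nabla Z$ and $\delta^2K_\varphi K_\varphi U\to(c\cdot\nabla)^2Z$ in every $H^m$. Therefore $c\times(c\cdot\nabla)^2Z(0)=0$ for all $Z$. This is false when $Z=(c\cdot x)^2e$ near $0$, with $0\ne e\perp c$.

**Step 2.** By Step 1 we may assume that $c=\varphi_0(x_0)$ and $c'=\chi_0(x_0)$ are linearly independent for some $x_0$. Choose the third axis along $c$. Take $Z$ as in Lemma 4.2, with
$$Z=\big(-x_1(\tfrac12+x_3),\,-x_2(\tfrac12+x_3),\,x_3+x_3^2\big)\quad\text{near }0 .$$
Such a field is obtained by cutting off the axisymmetric vector potential. Near the origin,
$$c-c\cdot\nabla Z=|c|\,(x_1,x_2,-2x_3),$$
which has a nondegenerate zero at $0$. Moreover $c'-c'\cdot\nabla Z(0)=\frac32(c_1',c_2',0)\neq0$. Both properties persist under $C^1_{\rm loc}$ convergence, so Lemma 4.2 completes the proof. ∎

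### 4.3 Proof of Proposition 4.1

Let $P$ be continuous on a compact set $K\subset\mathbb R$. Call $P$ *computable* if the following holds. For every $\eta>0$ and every $c>0$ with $c\max|P|<r_0$, there are $\epsilon>0$ with $\epsilon\max_K|x|<r_0$ and an operation $\Phi$ such that
$$\big\|\Phi([\epsilon x])-[cP(x)]\big\|\le\eta\qquad\text{for all }x\in K .$$
Uniform limits of computable functions are computable. So are compositions, by (R), provided the later operation is chosen first.

**Step 1: affine functions and $x^2$.** Let $\alpha\ne0$ and $\beta\in\mathbb R$. A translation turns $[\epsilon x]$ into $\epsilon(x+\beta)h_0+O(\epsilon^2)$. Apply Lemma 4.1 at a point $x_1$ where $h_0(x_1)\ne0$. Choose $R$ and $\epsilon$ so that $\kappa_n\epsilon R^{-1}h_0(x_1)=c\alpha c_0$. As $n\to\infty$ the output tends to $[c\alpha(x+\beta)]$.

Next, $[\epsilon x]=\epsilon xh_0+\epsilon^2x^2\chi_0+O(\epsilon^3)$ for some $\chi_0\in H^\infty$. By Lemma 4.3, a fixed operation turns this into a field that is $O(\epsilon)$ in $H^3$ and whose value at $x_1$ is $\epsilon^2x^2\chi(x_1)+O(\epsilon^3)$, with $\chi(x_1)\neq0$. Apply Lemma 4.1 with $\kappa_n\epsilon^2R^{-1}\chi(x_1)=c\,c_0$. The output tends to $[cx^2]$.

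**Step 2: three limits.** The function $\exp x=\lim(1+2^{-n}x)^{2^n}$ is computable. So is $\cos x$, which is the limit of $n$ iterations of $y\mapsto2y^2-1$ applied to $1-2^{-2n-1}x^2$.

Let $p(x)=x(1+x)/2$, with iterates $p^n$. For $x\ge0$,
$$2^np^n(x)=x\prod_{j<n}(1+p^j(x))$$
increases with $n$. The limit is finite, continuous and strictly increasing on $[0,1)$. It tends to infinity as $x\uparrow1$, and it is infinite on $[1,\infty)$. By Dini's theorem,
$$\Upsilon(x)=-\lim_n\exp(-2^np^n(x))$$
is computable on compact subsets of $[0,\infty)$. It is strictly increasing on $[0,1]$ and vanishes on $[1,\infty)$.

**Step 3: step functions.** Consider finitely many disjoint compact intervals, some of which may be points. An increasing affine map followed by $\Upsilon$ collapses the rightmost interval to $0$. It sends the others increasingly into $[-1,0)$.

For large $t$, the map $x\mapsto e^{tx}$ then sends the new point to $1$ and the other intervals into $(0,\frac14)$. The map $x\mapsto-(x-\frac14)^2$ moves the new point to the far left and preserves the order of the others. Repeating this procedure, we collapse all the intervals to distinct points $x_i$.

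For all but countably many $t$, the numbers $e^{tx_i}$ are linearly independent over $\mathbb Q$. By Kronecker's theorem, the functions $\alpha\cos(\beta e^{tx})$ then approximate any prescribed values at the $x_i$. So the function $P$ of the proposition is computable.

**Step 4: conclusion.** Take $c=1$ in the definition of computability, and let $\epsilon$ be the resulting input amplitude. By (R), it remains to send $\Psi^+(\gamma h)=\gamma h+O(\gamma^2)$ close to $[\epsilon\nu(h)]$.

Take $e$ as the third axis. Apply Lemma 4.2 at $x_*$ to a basis of $E^+$, with $Z=(x_1,x_2,-2x_3)$ near $0$. This gives a background $U$ for which $(L_Uh)(x_*)$ is as close as we wish to $3\nu(h)e$, uniformly on $\mathcal K$. Follow $S_U$ by the operation of Lemma 4.1 at $x_*$, with $R^{-1}e=c_0$ and $3\kappa_n\gamma=\epsilon$, and take $n$ large. ∎

## 5 Embedding a Finite-State Chain

Larger indices $k$ will correspond to earlier times.

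**Proposition 5.1.** *Let $A_0,A_1,\dots$ be finite sets and let $2\le q_1\le q_2\le\cdots$ be integers. For $k\ge1$ and $a\in A_k$, let $S_k(a)\subset A_{k-1}$ have $q_k$ elements.*

*There are a force $f$ with the support, regularity and size stated in Theorem 2.1, times $t_k\downarrow0$ and Borel maps $\pi_k:H\to A_k$ with the following property. For every admissible $G$ and every Leray solution on any basis, the variables $X_k=\pi_k(u(t_k))$ satisfy, for all large $k$,*
$$\mathbb P\big(X_{k-1}\notin S_k(X_k)\big)\le1/q_k,\tag{5.1}$$
$$\mathbb P(X_{k-1}=Y)\le3/q_k\qquad\text{for every $\mathcal F_{t_k}$-measurable }Y.\tag{5.2}$$
*Each $t_k$ may be required to lie below a positive bound that depends in any prescribed way on $t_0,\dots,t_{k-1}$.*

On $[t_k,t_{k-1}]$ the force will have four parts. A *sensor* adds the noise to the current signal and amplifies the sum. An operation from Proposition 4.1 computes the next symbol. A *relay* carries this symbol to a much larger scale. A final *rest* makes every Leray solution small with high probability.

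We measure the noise by
$$N_0=\sup_{t\ne t'}\frac{\|GW(t)-GW(t')\|_3}{|t-t'|^{0.49}},\qquad N(t',s_*)=\sup_{t>0}\frac{\|GW(t'+t)-GW(t')\|_3}{t^{1/2}\max(t/s_*^2,\,s_*^2/t)^{0.01}} .$$
Both have expectation at most $C\|G\|$, by Kolmogorov's criterion and by Doob's inequality on dyadic intervals, respectively.

For consecutive periods starting at time $t'$ we take $z=GW-GW(t')$. A period of scale $s$ ends before $t'+4s^2$. So in Lemma 3.1 we may use either of the bounds
$$\alpha\le CN_0s^{0.98},\qquad\alpha\le CN(t',s_*)\,s\max(s/s_*,s_*/s)^{0.02}.\tag{5.3}$$

### 5.1 The Relay

**Lemma 5.1.** *There are an operator $J:V\to E^0$ with $Jh_0\ne0$ and a sequence of operations, called relays, whose dilation factors tend to infinity. A relay that ends at scale $s\le 1$ has cost at most $Cs^{1/2}$ and duration $s^2(1+o(1))$. If it starts from a state $w$ with $\|w\|\le r$, and if $N_0s^{0.48}\le r$, then its final state is*
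$$Jw+O(\|w\|^2+N_0s^{0.48})+o(1).$$
*Here $o(1)$ tends to zero uniformly along the sequence.*

*Proof.* Choose $n,n'\to\infty$ along a sequence such that $\Gamma^0_n\Gamma^-_{n'}\to c\in(0,\infty)$, $(\Theta^0)^n\to\Theta_1$ and $(\Theta^-)^{n'}\to\Theta_2$. The limits $\Theta_1,\Theta_2$ are invertible. By Lemmas 3.2 and 3.3(i), there are rigid motions $g_1,g_2$ such that
$$J:=c\,\Theta_1Q^0g_2\Theta_2Q^-g_1\quad\text{satisfies}\quad Jh_0\ne0 .$$
The relay consists of $g_1$, then $n'$ periods with $U^-$, then $g_2$, then $n$ periods with $U^0$. Its cost and duration are geometric sums.

In the first part, Lemma 3.5 applies with $\theta=CN_0(2^{-n}s)^{1.98}=o(1/\Gamma_n^0)$. It gives
$$\Gamma^-_{n'}\big(\Theta_2Q^-g_1w+O(\|w\|^2)+o(1)\big).$$
In the second part, apply Lemma 3.4 with $b_j=0$, with all noise terms placed in $\varrho_j$, and with $\theta=CN_0s^{1.98}$. The ambient path itself contributes $O(N_0s^{0.48})$ to the final state. ∎

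### 5.2 The Sensor

**Lemma 5.2.** *There are a functional $\nu(h)=e\cdot h(x_*)$ on $E^+$ and a nonzero $\nu_*\in V'$ with the following property. For each small $\tau>0$ there is $c(\tau)>0$ such that, for $\kappa\in(0,1]$, $\gamma\in(0,r]$ and all sufficiently small $s$, there is an operation, called a sensor, that ends at scale $s$. It starts at a scale $o(s)$, has duration at most $s^2$ and has cost at most $Cs^{1/2}$.*

*Let it start at time $t'$ from a state $v$ with $\|v\|\le r$. Suppose that $\kappa N\le1$, where $N=N(t',s_*)$ for a certain deterministic $s_*$. Then its final state is*
$$\Psi^+\big(\gamma(m(v)+\Xi)\big)+o(1),$$
*uniformly as $s\to0$ with $\tau,\kappa,\gamma$ fixed. Here $m$ is a continuous deterministic map into $E^+$, and*
$$\|m(v)\|\le C\|v\|,\qquad\nu(m(v))=\beta\nu'(v)+O(\|v\|^2),\tag{5.4}$$
*where $c(\tau)\le\beta\le1$ and $\|\nu'-\nu_*\|_{V'}\le\tau$. The variable $\Xi\in E^+$ is centered Gaussian and independent of $\mathcal F_{t'}$. With $x$ the center of the final frame,*
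$$\|\Xi\|\le C\kappa N,\qquad\operatorname{Var}\nu(\Xi)\ge c(\tau)^2\kappa^2|G(x)|^2.\tag{5.5}$$

*Proof.* **Choice of the operation.** Choose $\nu$ with $\nu Q^+\ne0$. Since $De^{3\Delta}$ has dense range, Lemma 3.3(i) gives a rigid motion $g$ with $\nu Q^+De^{3\Delta}gQ^-\ne0$. Let $U'$ be a small background given by Lemma 3.3(ii) for the functional $\nu Q^+$. Then
$$\nu_*:=\nu Q^+\Lambda_{U'}gQ^-\ne0 .$$

The sensor consists of $n'$ periods with $U^-$, the motion $g$, one period with $U'$, and $n$ periods with $U^+$. The period with $U'$ has scale $s_*=2^{-n-1}s$. We restrict $n$ and $n'$ to sets with bounded gaps on which $(\Theta^+)^n$ and $(\Theta^-)^{n'}$ are close to the identity, in terms of $\tau$.

Now $4^{-n}\Gamma_n^+\to\infty$ and $\Gamma^-_{n'}\to0$, and both sequences have bounded consecutive ratios. So we can choose first $n$ and then $n'$ such that
$$c\gamma\kappa\le\Gamma^+_ns_*^2\le\gamma\kappa,\qquad c\le\beta:=\Gamma^+_n\Gamma^-_{n'}/\gamma\le1,\tag{5.6}$$
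with $c>0$ depending only on $\tau$. Both $n$ and $n'$ tend to infinity as $s\to0$. The first condition gives $2^{n/4}\le4s^{-2}$, and hence $2^{0.02n}\le Cs^{-0.16}$.

**The final state.** We use Lemma 3.1 and the second bound in (5.3). In the damping part, Lemma 3.5 applies with $\theta=CNs_*^2$ and $\theta'=s_*^{1/2}$. Its error is $o(1/\Gamma_n^+)$. So is the error in the period with $U'$.

In the amplifying part we have $\|b_j\|\le CNs_*^22^{2.02j}$. Lemma 3.4 applies with
$$A=C\gamma,\qquad\theta=CNs^22^{0.02n}\to0 .$$
At the end, the ambient path has size at most $CNs^{1/2}2^{0.02n}$, which also tends to zero. This proves the formula for the final state, with
$$\gamma\,m(v)=\Gamma_n^+(\Theta^+)^nQ^+\Lambda_{U'}\,g\,(F^-)^{n'}(v).$$
The variable $\gamma\Xi$ is the sum of all contributions of the terms $s\,b_U[\zeta]$ from Lemma 3.1. It is linear in the increments of $W$ after $t'$. Lemmas 3.2 and 3.5 give (5.4). The geometric bounds on the $b_j$, together with (5.6), give $\|\Xi\|\le C\kappa N$.

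**The variance.** Condition on $W$ outside the period with $U'$. What remains random is a family of independent Brownian bridges $B_j$ on $[0,3]$. They contribute to $\nu(\Xi)$ the term
$$\frac{\Gamma_n^+s_*^2}{\gamma}\sum_j\int_0^3\tilde k(t)\cdot R^{-1}g_j(x)\,B_j(t)\,dt .$$
Here $\tilde k$ is the kernel of Lemma 3.3(ii) for the functional $\nu(\Theta^+)^nQ^+$. It is close to $k_{U'}$, whose values span $\mathbb R^3$. The covariance of a Brownian bridge is positive definite. So the variance of the sum is at least a fixed multiple of $|G(x)|^2$, and (5.5) follows from (5.6). ∎

### 5.3 Construction of the Force

We construct frames $\mathfrak f_k$ of scale $\ell_k$ at the times $t_k=2\ell_k^2$. Stage $k$ occupies $[t_k,t_{k-1}]$ and leads from $\mathfrak f_k$ to $\mathfrak f_{k-1}$.

**Step 1: constants fixed in advance.** Identify $A_k$ with $\{1,\dots,|A_k|\}$. Put $L_0=0$, $L_k=kq_k$ for $k\geq1$, and $\lambda_k=2+L_k$. By Lemma 3.3(i), choose a rigid motion $g_k$ such that
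$$J_k=g_kD_{\lambda_k}e^{(2\lambda_k^2-1)\Delta}J,\qquad v_k^*=J_kh_0\qquad\text{satisfy}\qquad\nu_*(v_k^*)\ne0 .$$
Choose $\tau_k\le1$ so small that $|\nu'(v_k^*)|\ge\frac12|\nu_*(v_k^*)|$ whenever $\|\nu'-\nu_*\|\le\tau_k$. Below, $C_k$ denotes constants depending only on these choices and on $|A_k|$.

Consider a relay that ends at scale $s=\ell_k/\lambda_k$. Follow it by a rest with zero force, of duration $(2\lambda_k^2-1+o(1))s^2$, and by the change of frame $g_kD_{\lambda_k}$. By Lemma 5.1, a small state $w$ is sent to
$$J_kw+O\big(C_k(\|w\|^2+N_0\ell_k^{0.48})\big)+o(1),\tag{5.7}$$
provided $N_0\ell_k^{0.48}$ is small.

The sensor of stage $k$ will have $\tau=\tau_k$ and will determine $\beta$ and $\nu'$. For $k=0$ we take $\beta=1$ and $\nu'=\nu_*$. Given $\delta_k>0$, the symbol $a\in A_k$ will be represented by the state $x_{k,a}v_k^*$, where
$$x_{k,a}=\frac{a\,\delta_k}{\beta\,\nu'(v_k^*)},\qquad|x_{k,a}|\le C_k\delta_k .$$
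Put $\eta_k=\delta_k/C$, with $C$ large. Now fix $\delta_k$ so small that the following hold, whatever $\beta$ and $\nu'$ turn out to be.

(a) We have $|x_{k,a}|<r_0$. For $w$ close to $[x_{k,a}]$, formula (5.7) applies, and its linear and quadratic terms lie within $\eta_k/2$ of $x_{k,a}v_k^*$.

(b) The balls $\{\|v-x_{k,a}v_k^*\|\le\eta_k\}$ are disjoint and contained in $\{\|v\|\le r\}$. For $k\ge1$, we have $|\nu(m(v))/\delta_k-a|\le\frac14$ on the ball of index $a$.

This is possible because all the nonlinear errors are $O(C_k\delta_k^2)$. We let $\pi_k$ equal $a$ on the states represented in $\mathfrak f_k$ by the ball of index $a$, and $1$ elsewhere.

We shall always take $\ell_k\le L_{k+1}^{-3}$. We also take it so small that the noise term in (5.7) is small, and in particular at most $\eta_k/4$, when $N_0\le L_{k+1}$. Start with any sufficiently small $\ell_0$.

**Step 2: stage $k$.** Suppose that $\mathfrak f_{k-1}$ and the numbers $x_{k-1,b}$ are known. Take $\kappa=\delta_k/(CL_k)$, with $C$ large. By (5.5), the variable $\xi=\nu(\Xi)/\delta_k$ satisfies
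$$|\xi|\le\tfrac18\quad\text{when }N\le L_k .$$
Its standard deviation is at least $\sigma_k:=c(\tau_k)\kappa/(k\delta_k)$ when $|G(x)|\ge1/k$.

Divide $\mathbb R$ into equal *blocks* of length at most $\sigma_k$, such that each interval $[a-\frac12,a+\frac12)$ is a union of blocks. Divide each block into $q_k$ equal *cells*. In a block contained in $[a-\frac12,a+\frac12)$, with $a\in A_k$, label the cells bijectively by $S_k(a)$. In all other blocks use $S_k(1)$. The *core* of a cell is the concentric closed interval of relative length $1-1/L_k$.

Let $\mathcal K$ be the set of $h\in E^+$ such that $\nu(h)/\delta_k$ lies in a core and $\|h\|\le C$. Here $C$ bounds $\|m(v)+\Xi\|$ in Lemma 5.2. Let $P(\nu(h))=x_{k-1,b}$, where $b$ is the label of that core. Proposition 4.1 gives $\gamma\le r$ and an operation $\Phi$ accurate enough for (a), with index $k-1$, to apply to its output with room to spare.

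Stage $k$ consists of the sensor, the operation $\Phi$, a relay ending at scale $s=\ell_{k-1}/\lambda_{k-1}$, and a rest. We choose the relay last, and very long. The scales of $\Phi$ and of the sensor are then as small as we like. Lemma 5.2 supplies a sensor that ends at the required scale, and its initial frame defines $\mathfrak f_k$.

Start this sensor at $t_k=2\ell_k^2$. The relay then ends at time $s^2(1+o(1))$, and we let the rest last until $t_{k-1}$. Thus (5.7) applies. By (R), Lemma 5.2 and (a), a sufficiently long relay gives the following property.

> **(P)** Suppose that the state $v$ at time $t_k$ has $\|v\|\le r$, that $N_0,N\le L_k$, and that $y=\nu(m(v))/\delta_k+\xi$ lies in a core with label $b$. Then the strong solution exists up to $t_{k-1}$, and it ends within $\eta_{k-1}$ of $x_{k-1,b}v^*_{k-1}$.

By lengthening the relay we also arrange three further properties. The cost of the stage is at most $Cs^{1/2}$, with $C$ independent of $k$. We have $\ell_k\le s/4$. Finally, $\ell_k$ satisfies the restrictions of Step 1 and any further prescribed upper bound.

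**Step 3: the force.** Let $f$ be the sum of the forces of all the stages. Summing a geometric series gives
$$\text{cost of }f|_{(0,t_k)}\le C(\ell_k/\lambda_k)^{1/2}.\tag{5.8}$$
In particular $f$ is as small as required if $\ell_0$ is small.

All supports and centers in stage $k$ lie within $C_{k-1}\ell_{k-1}$ of the center of $\mathfrak f_{k-1}$. We may require this distance to be at most $2^{-k}$. The centers then converge, and we translate their limit to the origin. So $f$ is compactly supported and smooth outside $(0,0)$.

### 5.4 Proof of Proposition 5.1

Fix an admissible $G$ and a Leray solution. Constants may now depend on $G$. Take $k$ so large that $t_{k-1}\le T$ and $|G(x)|\ge1/k$ at the center of the sensor of stage $k$.

The inequality $\mathbb E\,\mathcal E(t)\le0$ and the Cauchy–Schwarz inequality give
$$\sup_{t\le t_k}\mathbb E|u(t)|^2+\mathbb E\int_0^{t_k}|\nabla u|^2\le C\big(\|f\|^2_{L^1(0,t_k;L^2)}+t_k\big).$$
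Passing to the frame $\mathfrak f_k$ divides the left side by $\ell_k$. By (5.8), the result is at most $C(1/\lambda_k+\ell_k)\le C/L_k$. So there is a time $t'\in[\ell_k^2,\frac32\ell_k^2]$, regular in the sense of Lemma A.1, at which $\mathbb E\|u(t')\|^2\le C/L_k$ in this frame.

The force vanishes on $[t',t_k]$. Let $\mathcal C_k\in\mathcal F_{t_k}$ be the event that $u(t')$, and the noise increments on $[t',t_k]$, are smaller in $\mathfrak f_k$ than a suitable fixed constant. Then $\mathbb P(\mathcal C_k^c)\le C/L_k$. On $\mathcal C_k$, the strong solution from $u(t')$ reaches a state $v_k$ with $\|v_k\|\le r$ at time $t_k$. By Lemma A.1, $u$ coincides with this strong solution for as long as the latter exists.

Put $y=\nu(m(v_k))/\delta_k+\xi$, where the first term is replaced by $0$ off $\mathcal C_k$. The first term is $\mathcal F_{t_k}$-measurable. The variable $\xi$ is Gaussian and independent of $\mathcal F_{t_k}$, and its standard deviation is at least the block length.

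Comparing the Gaussian density with its upper Riemann sum gives the following bound. If a set occupies a fraction at most $p$ of each block, then it contains $y$ with conditional probability at most $2p$, given $\mathcal F_{t_k}$. Consequently the event
$$\mathcal H_k=\mathcal C_k\cap\{N_0\le L_k,\ N\le L_k\}\cap\{y\text{ lies in a core}\}$$
satisfies $\mathbb P(\mathcal H_k^c)\le C/L_k\le1/(2q_k)$ for large $k$.

On $\mathcal H_k$, property (P) shows that $X_{k-1}$ is the label of $y$. Each label occupies at most a fraction $1/q_k$ of each block. This proves (5.2).

On $\mathcal H_k\cap\mathcal H_{k+1}$, the state $v_k$ lies in the ball of index $X_k$. By (b), $|y-X_k|\le\frac14+\frac18$. So the label of $y$ belongs to $S_k(X_k)$. This proves (5.1). ∎

## 6 Proof of Theorem 2.1

### 6.1 The Chain and a Decoding Lemma

Let $\mathbb F_k$ be the field with $q_k=2^{2^k}$ elements, and put $A_{k-1}=\mathbb F_k^2$. Then $|A_k|=q_k^4$. So we may identify $A_k$ with the set of polynomials of degree at most three over $\mathbb F_k$. Let $S_k(a)\subset A_{k-1}$ be the graph of the polynomial $a$. Then
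$$|S_k(a)|=q_k,\qquad|S_k(a)\cap S_k(a')|\le3\quad\text{for }a\ne a'.\tag{6.1}$$

Fix a basis, times $t_k$, an index $m$ and an $A_m$-valued random variable $Y$. Define $\phi_m(a)=\mathbb P(Y=a\,|\,\mathcal F_{t_m})$. For $k>m$ and $a\in A_k$, define
$$\phi_k(a)=\min_{I\subset S_k(a),\ |I|\le3}\ \mathbb E\Big[\max_{b\in S_k(a)\setminus I}\phi_{k-1}(b)\,\Big|\,\mathcal F_{t_k}\Big].\tag{6.2}$$
These variables do not depend on any solution. The next lemma is a form of Vershik's criterion, adapted to chains whose transition laws are not known exactly.

**Lemma 6.1.** *Let $X_k$ be $\mathcal F_{t_k}$-measurable and satisfy (5.1) and (5.2) for all $k>m$. Suppose that*
$$\sum_{k>m}10/q_k\le\tfrac1{16},\qquad\mathbb P(Y=X_m)\ge\tfrac78 .$$
*Then for every $k>m$ and every $\mathcal F_0$-measurable family $(\psi(a))_{a\in A_k}$,*
$$\mathbb E\max_a|\phi_k(a)-\psi(a)|>\tfrac18 .$$

*Proof.* We first claim that
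$$\phi_k(a)+\phi_k(a')\le1\qquad\text{for }a\ne a'.\tag{6.3}$$
This is clear for $k=m$. For the inductive step, use $I=S_k(a)\cap S_k(a')$ in (6.2) for both terms, which is allowed by (6.1). The two maxima then run over disjoint sets, so their sum is at most $1$.

Next let $I^*$ be an $\mathcal F_{t_k}$-measurable minimizer in (6.2) for $a=X_k$. By (5.1), and by (5.2) applied to each element of $I^*$,
$$\mathbb E\phi_k(X_k)=\mathbb E\max_{b\in S_k(X_k)\setminus I^*}\phi_{k-1}(b)\ge\mathbb E\phi_{k-1}(X_{k-1})-\frac{10}{q_k}.$$
Since $\mathbb E\phi_m(X_m)=\mathbb P(Y=X_m)$, we obtain $\mathbb E\phi_k(X_k)\ge\frac{13}{16}$.

Let $Z$ be an $\mathcal F_0$-measurable maximizer of $\psi$, and let $d=\max_a|\phi_k(a)-\psi(a)|$. Then $\phi_k(Z)\ge\phi_k(X_k)-2d$. On $\{X_k\ne Z\}$, inequality (6.3) gives $\phi_k(X_k)\le\frac12+d$. Using (5.2) with index $k+1$, we find
$$\tfrac{13}{16}\le\tfrac12+\mathbb Ed+3/q_{k+1}\le\tfrac9{16}+\mathbb Ed .\qquad∎$$

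### 6.2 Choice of the Times and Conclusion

For each $i$ and $m$, choose a sequence $(Y_{i,m,j})_j$ of $A_m$-valued variables on $\mathcal S_i$ that is dense, for convergence in probability, among the $\mathcal F_1$-measurable ones. This is where separability is used.

Suppose that $t_0,\dots,t_{k-1}$ have been chosen. For $i,m,j<k$, the family $\phi_{k-1}$ associated with $Y_{i,m,j}$ is then determined. Define $\psi$ by (6.2), with $\mathcal F_0$ in place of $\mathcal F_{t_k}$. By right continuity of the filtration and reverse martingale convergence,
$$\mathbb E\max_a|\phi_k(a)-\psi(a)|\le\tfrac18\tag{6.4}$$
for all sufficiently small $t_k$, simultaneously for these finitely many triples. Let $f$ be the force given by Proposition 5.1 with these upper bounds on the times.

Suppose that there is a Leray solution on $\mathcal S_i$. Fix $m$ so large that (5.1) and (5.2) hold for $k>m$ and the sum in Lemma 6.1 is at most $1/16$. Choose $j$ with $\mathbb P(Y_{i,m,j}=X_m)\ge7/8$. For $k>\max(i,m,j)$, inequality (6.4) contradicts Lemma 6.1.

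Now suppose that there is a Leray solution on a noise-generated basis, and fix $m$ in the same way. The $\sigma$-fields $\mathcal F_0\vee\mathcal G_{t_j,t_m}$ increase to $\mathcal F_{t_m}$ as $j\to\infty$. So for some $j>m$ there is an $\mathcal F_0\vee\mathcal G_{t_j,t_m}$-measurable $Y$ with $\mathbb P(Y=X_m)\ge7/8$.

The field $\mathcal G_{t_k,t_{k-1}}$ is independent of $\mathcal F_{t_k}$. By induction in (6.2), $\phi_k$ is therefore $\mathcal F_0\vee\mathcal G_{t_j,t_k}$-measurable for $m\le k<j$, and $\phi_j$ is $\mathcal F_0$-measurable. Taking $\psi=\phi_j$ contradicts Lemma 6.1. This proves Theorem 2.1. ∎

## 7 Applications

Recall that one filtration is *immersed* in another if each of its martingales is a martingale of the larger one.

**Corollary 7.1.** *Let $f$ be as in Theorem 2.1 and let $G$ be admissible.*

(i) *There is no probabilistically strong Leray solution. This remains so if the filtration of $W$ is enlarged by independent Wiener processes, Poisson measures and initial random variables.*

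(ii) *The augmented natural filtration of a Leray solution $(u,W)$ is never immersed in a Brownian filtration, of any dimension.*

(iii) *Let $W$ be a Wiener process on some $\mathcal S_i$ or on a noise-generated basis. No sequence of adapted processes converges in probability, in $L^2(0,T;L^2_{\rm loc})$, to a process satisfying Definition 2.1(i), (ii) and the pathwise inequality (2.1).*

*Proof.* The filtrations in (i) are noise-generated. For (ii), the tower property shows that $(u,W)$ is a Leray solution for its natural filtration. Immersion preserves the Wiener property and the conditional expectations in Definition 2.1(iii), so we would obtain a solution on a Brownian basis. In (iii), the limit would be adapted by weak continuity, and hence would be a Leray solution on the given basis. ∎

Part (iii) applies to Galerkin schemes and to explicit or implicit time discretizations, including randomized ones. For this force, their convergence in law to Leray solutions cannot be improved to convergence in probability, even along a subsequence.

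**Remark 7.1.** Separability cannot be omitted from Theorem 2.1. Take the product, over all pairs $(f,G)$, of the bases given by Proposition A.1. Each factor is immersed in the product, so this nonseparable basis carries a Leray solution for all data.

## Appendix: Technical Complements

### A.1 Weak–Strong Uniqueness

The following is Serrin's argument in the supermartingale setting; compare [FR]. Call $s\in(0,T)$ *regular* if $\mathbb E\|u(s)\|^2<\infty$ and the conditional inequality in Definition 2.1(iii) holds from $s$. Almost every time is regular.

**Lemma A.1.** *Let $f$ be smooth and compactly supported on $[s,T]\times\mathbb R^3$, and let $s$ be regular. Almost surely, $u$ coincides with the maximal strong solution $\bar u$ starting from $u(s)$, throughout the lifetime of $\bar u$.*

*Proof.* Fix $t\in(s,T)$ and $n$. Let $\tau$ be the minimum of $t$ and the first time after $s$ at which $\|\bar u\|\ge n$. Approximate $\tau$ from above by stopping times taking finitely many regular values. The process $\mathcal E$ is lower semicontinuous and is bounded below by an integrable variable. Discrete optional stopping and Fatou's lemma give $\mathbb E(\mathcal E(\tau)-\mathcal E(s))\le0$.

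Apply Itô's formula to $|\bar u|^2$ and to $(u,\bar u)$. The second application is justified by spatial mollification, since $B(u,u)\in L^{4/3}_tV'$ and $\bar u\in C_tV$. With $w=u-\bar u$, we obtain
$$|w(\tau)|^2+2\int_s^\tau|\nabla w|^2=\mathcal E(\tau)-\mathcal E(s)-2\int_s^\tau(u,G\,dW)+2\int_s^\tau(w\cdot\nabla w,\bar u).$$
Before time $\tau$, the last integrand is bounded by
$$Cn|w|^{1/2}|\nabla w|^{3/2}\le|\nabla w|^2+C_n|w|^2 .$$
Taking expectations and applying Gronwall's lemma in $t$ gives $w(\tau)=0$. Now let $n\to\infty$. ∎

### A.2 Existence on Some Basis

The next result is not used in the proof of Theorem 2.1. It is the classical compactness construction [Le, FG, FR], and we recall the argument in the form needed on the whole space.

**Proposition A.1.** *For $f\in L^1(0,1;L^2)$ and $\|G\|<\infty$, there is a Leray solution over $[0,1]$ on some separable basis.*

*Proof.* Replace $B(u,u)$ by $B(\rho_\epsilon*u,u)$, where $\rho_\epsilon$ is a mollifier. This equation has a unique global adapted solution $u_\epsilon$ on the Wiener space. It satisfies (2.1) with equality, and its energy has moments of all orders, uniformly in $\epsilon$.

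Let $z=GW$ range over a compact subset of $C_tH^3$. Then $w_\epsilon=u_\epsilon-z$ is bounded in $L^\infty_tH\cap L^2_tV$, and $\partial_tw_\epsilon-\Pi f$ is bounded in $L^{4/3}_tV'$. The velocity is bounded in $L^3_{t,x}$, and the convective pressure is bounded in $L^{3/2}_{t,x}$.

Test the equation with $\vartheta_Rw_\epsilon$, where the cutoff $\vartheta_R$ vanishes for $|x|\le R$ and equals one for $|x|\ge2R$. The terms containing $\nabla\vartheta_R$ are $O(1/R)$. The source terms are controlled by the tails of $\Pi f$, $\nabla z$ and $\Delta z$. Hence $\sup_t\int\vartheta_R|w_\epsilon|^2\to0$ as $R\to\infty$, uniformly in $\epsilon$ and $z$. With the Aubin–Lions lemma, this shows that the laws of $u_\epsilon$ are tight in $L^2_tH\cap C_tH_{\rm weak}$.

The Skorokhod–Jakubowski theorem gives an almost sure limit $(u,W)$. It satisfies Definition 2.1(i) and (ii) for its augmented natural filtration, which is separable. Along a subsequence, $u_\epsilon(s)\to u(s)$ in $L^2(\Omega;H)$ for almost every $s$. Multiply the energy identity between $s$ and $t$ by a nonnegative bounded continuous functional of the paths up to time $s$, take expectations, and apply Fatou's lemma. This gives (iii) for the natural filtration. That filtration agrees with its right-continuous augmentation, up to null sets, at all but countably many times. ∎
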